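\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,mdframed}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\spara}[1]{\smallskip\noindent\textbf{#1}}

\title{From Correlation Clustering to Metric Repair:\\ A Constant-Factor Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\emph{Correlation clustering} asks for the fewest corrections that make a table of binary dissimilarities consistent. For real-valued dissimilarities the same question is called \emph{metric repair}: change as few entries as possible so that the triangle inequality holds.

The binary case has had constant-factor approximations for two decades, while the best known factor for metric repair is $O(\log n)$. We give a deterministic polynomial-time $12$-approximation. It rests on a structural fact: any set of pairs that meets all violated triangles can be completed to a repair at most six times as large. We obtain the same factor for increase-only repair, for asymmetric distances, and for transitivity editing, the directed form of correlation clustering.

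We also show that $Q$ queries to the table suffice to estimate the optimal cost within a constant factor and an additive $O(n^3/Q)$, although writing down a good repair requires $\Omega(n^2)$ queries.
\end{abstract}

\section{Introduction}

In \emph{metric repair}, also known as \emph{metric violation distance}~\cite{GJ,FRV}, the input is a set $V$ of $n$ points and a symmetric function $D:V\times V\to\mathbb R_{\ge0}$ with zero diagonal. Three distinct points $u,v,w$ form a \emph{broken triangle} if
\[
D(u,w)>D(u,v)+D(v,w).
\]
We call $uv$ and $vw$ its \emph{short sides}. A \emph{metric} is a function of the same kind with no broken triangle. The task is to find a metric $\rho$ minimizing
\[
\cost(\rho)=\Big|\Big\{\{u,v\}\in\tbinom V2:\ \rho(u,v)\ne D(u,v)\Big\}\Big|.
\]
We write $\OPT$ for the minimum. Distinct points may be at distance zero, but if the input has no such pair, neither will the metrics we output.

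When $D$ takes values in $\{0,1\}$, this is exactly correlation clustering~\cite{BBC}. A clustering is a $\{0,1\}$-valued metric. Conversely, for any metric $\rho$, the relation $\rho(u,v)=0$ is a clustering that agrees with $D$ wherever $\rho$ does. Real values arise when pairwise comparisons are measurements rather than yes/no answers. Many methods for clustering and similarity search need the triangle inequality, and a few corrupted measurements can destroy it.

The binary case is tractable because its inconsistencies are local. The pivot algorithm of Ailon, Charikar and Newman~\cite{ACN} charges all its errors to broken triangles. Garc\'ia-Soriano, Kutzkov, Bonchi and Tsourakakis~\cite{GKBT} showed that stopping it after $Q$ queries gives expected cost $3\cdot\OPT+O(n^3/Q)$.

For real values it has been unclear whether triangles carry enough information. Suppose that $D(a,v)=D(v,w)=D(w,b)=1$ and $D(a,b)=4$, and discard the diagonals $aw$ and $vb$. No triangle is left, yet no metric agrees with the four remaining entries. Such \emph{broken cycles} can have any length. Pivoting handles them at the price of a factor $O(\log n)$~\cite{CFLM}, which to our knowledge is the best guarantee so far. This leaves the following question.

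\begin{mdframed}
\begin{problem}
Can metric repair be approximated within a constant factor in polynomial time? Can its optimal cost be estimated that well from a small part of the input?
\end{problem}
\end{mdframed}

\spara{Contributions.} Let $\tau$ be the least number of pairs that meet every broken triangle. Clearly $\tau\le\OPT$.
\begin{itemize}
\item We prove that $\OPT=O(\tau)$, and give a combinatorial $21$-approximation that runs in time $O(n^4)$ (Theorem~\ref{thm:main}). Two refinements yield $\OPT\le6\tau$ and a $12$-approximation (Theorem~\ref{thm:twelve}). The problem is APX-hard, so only the constant can be improved unless $\mathrm P=\mathrm{NP}$.
\item We obtain $12$-approximations for asymmetric distances, transitivity editing and increase-only repair (Theorems~\ref{thm:variants} and~\ref{thm:twelve}).
\item We estimate $\OPT$ within a constant factor and an additive $O(n^3/Q)$ using $Q$ queries (Theorem~\ref{thm:estimate}). No such trade-off is possible for producing the repaired table itself (Theorem~\ref{thm:lb}).
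\end{itemize}
These results concern general dissimilarities. They do not improve the known approximation ratios for the symmetric binary case.

\section{Related work}

\spara{Correlation clustering.} The problem was introduced in~\cite{BBC} and is APX-hard~\cite{CGW}. Pivoting gives a factor $3$~\cite{ACN}, and Garc\'ia-Soriano and Schohn~\cite{GS} recently obtained $1.3865+\varepsilon$. The additive term $n^3/Q$ is optimal for finding a clustering with $Q$ queries~\cite{GKBT}. Transitivity editing was studied from the parameterized viewpoint by Weller et al.~\cite{WKNU}.

\spara{Metric repair.} The problem is due to Gilbert and Jain~\cite{GJ} and to Fan, Raichel and Van Buskirk~\cite{FRV}. The latter characterize repairs as the sets of pairs that meet all broken cycles. They show that the general and increase-only versions are as hard to approximate as vertex cover, and give $O(\OPT^{1/3})$-approximations. Cohen-Addad, Fan, Lee and de Mesmay~\cite{CFLM} improved the general bound to $O(\log n)$. If entries may be missing at no charge, the problem is at least as hard as multicut~\cite{FGRSV}. Kernelization is studied in~\cite{BLL}.

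Constant factors are known when the output must be an ultrametric~\cite{CFLM,CG,AKLL} or a tree metric~\cite{Kip}. Bao, Kannan and Waingarten~\cite{BKW} study the query complexity of distinguishing exact metrics from tables that are far from every metric.

\spara{Techniques.} Like~\cite{FRV}, we first meet the short broken cycles and then deal with the long ones. Our contribution is the second step. It solves two assignment problems at each point and uses their dual prices to shorten paths. The facts about prices that we need are classical~\cite{Kuhn,DGS}, and we include their proofs. The triangle cover in Section~\ref{sec:improve} is Krivelevich's~\cite{Kri}; see~\cite{AT} for triangle covers in correlation clustering. Our estimator adapts to triangles the level tests with early stopping that Kapralov, Mitrovi\'c, Norouzi-Fard and Tardos~\cite{KMNT} designed for matchings.

\section{Algorithm and analysis}

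We first recall the Hungarian method~\cite{Kuhn}, in the form of an ascending auction~\cite{DGS}.

\spara{Markets.} Let $D_{\max}$ be the largest entry of $D$, and let $M=1+nD_{\max}$. A \emph{market} has finitely many \emph{items}, all with the same integer capacity $c\ge1$, and finitely many \emph{buyers}. Each buyer has a cost in $[0,\infty]$ for each item. There is also an outside option $\bot$, with cost $M$, price $0$ and unlimited capacity.

Given item prices in $[0,M]$, a buyer's \emph{favorites} are the options that minimize cost plus price. An \emph{equilibrium} consists of prices and an assignment of every buyer to a favorite, such that each item has at most $c$ buyers and only \emph{full} items (those with exactly $c$ buyers) have positive price.

A new buyer can be inserted into an equilibrium as follows. Mark the new buyer, and keep marking the favorites of marked buyers and the buyers assigned to marked items. If $\bot$ or a non-full item gets marked, shift the buyers along the chain that led to it, and stop. Otherwise raise the prices of all marked items at the same rate until some marked buyer gains a new favorite, and resume marking.

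Each raise preserves the equilibrium conditions, because the marked items are full and their buyers are marked. Prices stay at most $M$ because every marked item is a favorite of some buyer. Each raise marks a new option, so the procedure ends. With $b$ buyers and at most $n$ items, it takes time $O(bn)$ in the usual implementation. We will use the following property:
\begin{equation}\label{eq:load}
\text{an insertion adds one to the load of at most one item, and changes no other load.}
\end{equation}

\spara{\textsc{Prune}.} The main subroutine does not need $D$ to be symmetric, so we describe it for a directed graph $G=(V,E)$ without loops. The arc $(u,v)$ has length $D(u,v)$. An ordered pair of distinct points that is not in $E$ is \emph{missing}. We call $G$ \emph{locally consistent} if
\[
D(u,w)\le D(u,v)+D(v,w)\qquad\text{whenever }(u,v),(v,w),(u,w)\in E.
\]
In \textsc{Prune}, the missing pairs compete for short routes with two arcs, and we delete the arcs that sell out. Buyers are inserted one at a time, starting from zero prices.

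\begin{algorithm}[ht]
\caption{\textsc{Prune}$(G)$}
\begin{algorithmic}[0]
\For{each $a\in V$} \Comment{Forward market at $a$}
\State The items are the points $v$ with $(a,v)\in E$. The capacity is $2$.
\State A buyer $w\in V$ has cost $D(a,v)+D(v,w)$ for item $v$ if $(v,w)\in E$, and $\infty$ otherwise.
\State Insert every $w$ with $(a,w)\notin E$ as a buyer, including $w=a$.
\While{some full item $w$ is not yet a buyer}
\State Insert $w$ as a buyer.
\EndWhile
\State $A(a)\gets$ the set of full items.
\EndFor
\For{each $z\in V$} \Comment{Backward market at $z$}
\State The items are the points $w$ with $(w,z)\in E$. The capacity is $1$.
\State A buyer $v\in V$ has cost $D(v,w)+D(w,z)$ for item $w$ if $(v,w)\in E$, and $\infty$ otherwise.
\State Insert two copies of $v$ as buyers for every missing pair $(v,z)$.
\State $B(z)\gets$ the set of full items.
\EndFor
\State \Return $Z=\{(a,v):v\in A(a)\}\cup\{(w,z):w\in B(z)\}$.
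\end{algorithmic}
\end{algorithm}

\spara{\textsc{MarketRepair}.} Our algorithm discards a maximal family of disjoint broken triangles, prunes the remaining graph, and fills in the discarded entries by shortest paths.

\begin{algorithm}[ht]
\caption{\textsc{MarketRepair}$(D)$}
\begin{algorithmic}[0]
\State $H\gets\emptyset$
\While{some broken triangle has no side in $H$}
\State Add its three sides to $H$.
\EndWhile
\State $E\gets\{(u,v):u\ne v,\ \{u,v\}\notin H\}$
\State $Z\gets\textsc{Prune}((V,E))$
\State $E'\gets\{(u,v)\in E:(u,v)\notin Z\text{ and }(v,u)\notin Z\}$
\State \Return $\rho=\min\{D_{\max},\operatorname{dist}_{E'}\}$. \Comment{Shortest-path distance in $(V,E')$}
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
\textsc{MarketRepair} finds a metric of cost at most $21\cdot\OPT$ in time $O(n^4)$. If $H$ is replaced by any set of pairs that meets every broken triangle, the output is a metric of cost at most $7|H|$. In particular, $\tau\le\OPT\le7\tau$.
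\end{theorem}

\subsection{Analysis of \textsc{MarketRepair}}

We start by counting the deleted arcs.

\begin{lemma}\label{lem:count}
If $G$ has $m$ missing pairs, then $|Z|\le3m$.
\end{lemma}
\begin{proof}
Let $h^+(u)$ and $h^-(u)$ count the missing pairs that leave and enter $u$. The backward market at $u$ has $2h^-(u)$ buyers, so $|B(u)|\le2h^-(u)$.

Suppose that $|A(u)|=k\ge1$. By~\eqref{eq:load}, items fill one at a time and stay full. When the $k$-th item fills, there are at least $2k$ buyers. Each of them is one of the $h^+(u)+1$ initial buyers or one of the $k-1$ items that filled earlier. Hence $2k\le h^+(u)+k$, that is, $|A(u)|\le h^+(u)$. Summing over $u$ gives the claim.
\end{proof}

The output of \textsc{Prune} depends only on the final assignments, so in the analysis we may choose any prices that support them.

\begin{lemma}\label{lem:hall}
In any equilibrium, the prices can be changed, keeping the assignment, to give an equilibrium with the following property. If $X$ is a nonempty set of buyers, none of whom has $\bot$ as a favorite, and $\Gamma(X)$ is the set of all their favorites, then
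\[
c\,|\Gamma(X)|>|X|.
\]
\end{lemma}
\begin{proof}
The price vectors that form an equilibrium with the given assignment make up a nonempty compact set. Choose one with the largest sum, and suppose that $c|\Gamma(X)|\le|X|$.

Every buyer in $X$ is assigned to an item of $\Gamma(X)$. Hence all these items are full, and no other buyer is assigned to them. Their prices are below $M$, since each is strictly preferred to $\bot$ by some buyer.

Raise these prices by a small common amount. The buyers in $X$ keep their favorites, because they strictly preferred them to every option outside $\Gamma(X)$. Every other buyer pays the same as before, and no option has become cheaper. This is an equilibrium with a larger sum of prices, a contradiction.
\end{proof}

The next lemma is the heart of the proof. It says that long paths surviving the pruning give no shortcuts beyond those that two arcs already gave.

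\begin{lemma}\label{lem:key}
Let $G=(V,E)$ be locally consistent, let $Z=\textsc{Prune}(G)$, and let $a\ne b$. For every path from $a$ to $b$ in $E\setminus Z$, there is a path from $a$ to $b$ in $E$ that has at most two arcs and is no longer.
\end{lemma}
\begin{proof}
Give every market the prices of Lemma~\ref{lem:hall}, and let $p$ denote those of the forward market at $a$. For $z\in V$, define
\[
f(z)=\min\big\{D(a,v)+p(v)+D(v,z):\ (a,v)\in E,\text{ and }v=z\text{ or }(v,z)\in E\big\}.
\]
We may assume that the given path $a=u_0,u_1,\dots,u_k=b$ is simple. Let $\ell_j<M$ be the length of its first $j$ arcs. We prove by induction that $f(u_j)\le\ell_j$ for $1\le j\le k$. Since prices are nonnegative, the case $j=k$ implies the lemma.

As $(a,u_1)\notin Z$, the item $u_1$ is not full, so $p(u_1)=0$. Taking $v=u_1$ gives $f(u_1)\le\ell_1$.

For the inductive step, write $y=u_j$ and $z=u_{j+1}$, and let $x$ attain the minimum defining $f(y)$. If $x=y$, then $x$ is also a candidate for $f(z)$, and $f(z)\le f(y)+D(y,z)\le\ell_{j+1}$. So assume that $(x,y)\in E$.

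Let $q$ denote the prices of the backward market at $z$. Call $(v,w)$ a \emph{route} if $(a,v),(v,w),(w,z)\in E$, and define its \emph{value} as
\begin{equation}\label{eq:value}
D(a,v)+p(v)+D(v,w)+q(w)+D(w,z).
\end{equation}
Let $\mu$ be the least value of a route, and call the routes of value $\mu$ \emph{optimal}. The pair $(x,y)$ is a route, and $q(y)=0$ because $(y,z)\notin Z$. Therefore
\[
\mu\le f(y)+D(y,z)\le\ell_{j+1}<M.
\]
It remains to show that $f(z)\le\mu$.

\emph{Case 1: some optimal route $(v,w)$ has $v=z$ or $(v,z)\in E$.} Then $D(v,z)\le D(v,w)+D(w,z)$, trivially if $v=z$ and by local consistency otherwise. Using $v$ in the definition of $f(z)$ gives $f(z)\le\mu$.

\emph{Case 2: some optimal route $(v,w)$ has $(a,w)\in E$ and $w\notin A(a)$.} Then $p(w)=0$, and $D(a,w)\le D(a,v)+D(v,w)$ by local consistency. Using $w$ in the definition of $f(z)$ gives $f(z)\le D(a,w)+D(w,z)\le\mu$.

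Suppose that neither case holds. Let $F$ and $L$ be the sets of first and second coordinates of the optimal routes. Both are nonempty.

Since Case 2 fails, every $w\in L$ is a buyer in the forward market at $a$. For fixed $w$, the terms of~\eqref{eq:value} that depend on $v$ are exactly the cost plus price of item $v$ for this buyer. Their minimum is at most $\mu<M$, so $\bot$ is not a favorite. Moreover, every favorite $v$ of $w$ makes $(v,w)$ optimal, and so lies in $F$. Lemma~\ref{lem:hall} with capacity $2$ yields
\[
2|F|>|L|.
\]

Since Case 1 fails, $(v,z)$ is missing for every $v\in F$. Each such $v$ therefore contributes two buyers to the backward market at $z$. For fixed $v$, the terms of~\eqref{eq:value} that depend on $w$ are exactly the cost plus price of item $w$ for these buyers. As before, $\bot$ is not a favorite, and all their favorites lie in $L$. Lemma~\ref{lem:hall} with capacity $1$ yields
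\[
|L|>2|F|.
\]
The two inequalities contradict each other. Hence one of the cases holds, and the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $H$ meets every broken triangle, then $(V,E)$ is locally consistent. Let $(a,b)\in E'$. By Lemma~\ref{lem:key}, every path from $a$ to $b$ in $E'$ is at least as long as some path in $E$ with at most two arcs. By local consistency, that path has length at least $D(a,b)$. Hence $\rho(a,b)=D(a,b)$.

The function $\rho$ is a metric, since it is a truncated shortest-path distance in an undirected graph. There are $2|H|$ missing ordered pairs, so Lemma~\ref{lem:count} gives
\[
\cost(\rho)\le|H|+|Z|\le7|H|.
\]

The triangles chosen by the first loop share no side, and every metric differs from $D$ on a side of each. So that loop produces $|H|\le3\cdot\OPT$.

Finally, there are $2n$ markets, each with at most $2n$ buyers, and an insertion takes time $O(n^2)$. All other steps take time $O(n^3)$.
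\end{proof}

\subsection{Directed and increase-only versions}

In \emph{asymmetric repair}, neither $D$ nor $\rho$ needs to be symmetric, and the cost counts ordered pairs. In \emph{transitivity editing}, we must turn a reflexive relation into a reflexive and transitive one by inserting and deleting as few ordered pairs as possible. In \emph{increase-only repair}, $D$ is symmetric and the metric must satisfy $\rho\ge D$.

\begin{theorem}\label{thm:variants}
In time $O(n^4)$, asymmetric repair and transitivity editing can be approximated within a factor $12$, and increase-only repair within a factor $14$.
\end{theorem}
\begin{proof}
For asymmetric repair, take a maximal family of broken triangles whose arc sets $\{(u,v),(v,w),(u,w)\}$ are disjoint. Its size $\nu$ is at most the optimal cost. Let $E$ consist of all other arcs, and let $E'=E\setminus Z$. As before, $\rho=\min\{D_{\max},\operatorname{dist}_{E'}\}$ satisfies the triangle inequality and agrees with $D$ on $E'$. Its cost is at most $3\nu+9\nu$.

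For transitivity editing, let $D(u,v)=0$ if $(u,v)$ is in the relation and $D(u,v)=1$ otherwise, and run the same algorithm. Each of the $\nu$ triangles forces an edit. The relation $\rho(u,v)=0$ is reflexive and transitive, and it agrees with the input on $E'$.

For increase-only repair, build $H$ as follows: while some broken triangle has both short sides outside $H$, add those two sides. Every solution increases a short side of each chosen triangle, so $|H|$ is at most twice the optimal cost. Now every path from $a$ to $b$ in $E$ with at most two arcs has length at least $D(a,b)$, even when $\{a,b\}\in H$. Lemma~\ref{lem:key} therefore gives $\rho\ge D$, and Theorem~\ref{thm:main} gives $\cost(\rho)\le7|H|$.
\end{proof}

\subsection{A query-efficient estimator}

We return to symmetric $D$, which we now access by querying one entry at a time. Theorem~\ref{thm:main} reduces the estimation of $\OPT$ to that of $\tau$, which depends only on triangles. We make no attempt to optimize the constants here.

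\begin{theorem}\label{thm:estimate}
For every $Q\ge1$, there is an adaptive algorithm that makes at most $Q$ queries and returns a number $Y$ such that, with probability at least $3/4$,
\[
\OPT\le Y\le O(\OPT)+O(n^3/Q).
\]
\end{theorem}

Assume that $n\ge3$, and let $\Delta=n-2$ and $J=\lceil\log_2\Delta\rceil+1$. Following~\cite{KMNT}, we subject a pair $e$ to tests of levels $0,\dots,J-1$. A pair tends to fail when it lies in many broken triangles whose other sides pass the lower levels. Every call uses fresh randomness.

\begin{algorithm}[ht]
\caption{\textsc{Test}$(e,j)$}
\begin{algorithmic}[0]
\State $S\gets0$
\For{$2^j$ independent trials}
\State Pick a uniformly random point outside $e$, and query the triangle $\{e,e',e''\}$ it forms with $e$.
\If{the triangle is broken}
\For{$i=0,\dots,j$}
\State $S\gets S+2^{i-j}$. If $S\ge1/4$, \Return fail.
\State Run \textsc{Test}$(e',i)$ and \textsc{Test}$(e'',i)$. If either fails, end this trial.
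\EndFor
\EndIf
\EndFor
\State \Return pass.
\end{algorithmic}
\end{algorithm}

Let $\pi_j(e)$ be the probability that $e$ passes independent tests of levels $0,\dots,j-1$, with $\pi_0(e)=1$. Let $\Lambda=\sum_e(1-\pi_J(e))$.

\begin{lemma}\label{lem:test}
\textsc{Test}$(e,j)$ makes at most $6\cdot2^j$ queries, and $\tau/4\le\Lambda\le3528\,\tau$.
\end{lemma}
\begin{proof}
Each pair of recursive calls at level $i$ follows an increment $2^{i-j}$ that leaves $S<1/4$. So $i<j$, and the numbers $2^i$ sum to less than $2^j/4$ over all such pairs of calls. By induction, the number of queries is at most $3\cdot2^j+12\cdot2^j/4=6\cdot2^j$.

For the bounds on $\Lambda$, define
\[
w_i(e)=\frac{2^i}{\Delta}\sum_{\{e,e',e''\}\text{ broken}}\pi_i(e')\pi_i(e''),
\qquad
\lambda(e)=\sum_{i=0}^{J-1}\pi_i(e)w_i(e).
\]
Fix $e$ and omit it from the notation. Imagine that the test completes all its trials without returning early, skipping the recursive calls with $i=j$. The real test passes exactly when the final value of $S$ is below $1/4$. A trial reaches the increment with index $i$ with probability $2^{-i}w_i$. Using $\big(\sum_{i\le I}2^i\big)^2\le3\sum_{i\le I}4^i$, we obtain
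\begin{equation}\label{eq:moments}
\mathbb E[S]=\sum_{i\le j}w_i,\qquad
\operatorname{Var}[S]\le3\sum_{i\le j}2^{i-j}w_i.
\end{equation}
One trial that reaches index $j$ is enough to fail the test, so
\begin{equation}\label{eq:decay}
\pi_{j+1}\le\pi_j(1-2^{-j}w_j)^{2^j}\le\pi_j\exp(-w_j).
\end{equation}

We first show that $\lambda\le3$. We have $\pi_0w_0\le1$ and $w_{j+1}\le2w_j$. By~\eqref{eq:decay},
\[
\pi_{j+1}w_{j+1}\le2\pi_jw_j\exp(-w_j)\le2\pi_j\big(1-\exp(-w_j)\big)\le2(\pi_j-\pi_{j+1}),
\]
and the right-hand sides sum to at most $2$.

Next we show that $1-\pi_J\le392\lambda$. Let $k$ be the first level with $\sum_{i\le k}w_i>1/8$, or $k=J$ if there is none. For $j<k$, Chebyshev's inequality and~\eqref{eq:moments} give
\[
\pi_j-\pi_{j+1}\le192\,\pi_j\sum_{i\le j}2^{i-j}w_i\le192\sum_{i\le j}2^{i-j}\pi_iw_i.
\]
Summing over $j<k$ yields $1-\pi_k\le384\lambda$. If $k<J$, then also $\pi_k\le8\pi_k\sum_{i\le k}w_i\le8\lambda$. This proves the claim.

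Now give each broken triangle $t=\{e,e',e''\}$ the weight
\[
y_t=\sum_{i=0}^{J-1}\frac{2^i}{\Delta}\pi_i(e)\pi_i(e')\pi_i(e''),
\]
so that $\lambda(e)=\sum_{t\ni e}y_t$. Some $\tau$ pairs meet all broken triangles, and each has $\lambda\le3$. Hence $\sum_ty_t\le3\tau$, and
\[
\Lambda\le392\sum_e\lambda(e)=392\cdot3\sum_ty_t\le3528\,\tau.
\]

Finally, suppose that all three sides of a broken triangle have $\pi_J>3/4$. Since $2^{J-1}\ge\Delta$, each side has $w_{J-1}>9/16$. Then~\eqref{eq:decay} gives $\pi_J\le\exp(-9/16)<3/4$, a contradiction. So the pairs with $1-\pi_J\ge1/4$ meet every broken triangle, and $\Lambda\ge\tau/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
Let $N=\binom n2$. If $Q<24n$, return $N$. Otherwise draw $r=\lfloor Q/(24n)\rfloor$ independent uniform pairs and run all $J$ tests on each. One pair costs at most $6\cdot2^J\le24n$ queries.

Let $\widehat\Lambda$ be $N/r$ times the number of sampled pairs that fail some test. Its mean is $\Lambda$ and its variance is at most $N\Lambda/r$. So with probability at least $3/4$,
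\[
|\widehat\Lambda-\Lambda|\le2\sqrt{N\Lambda/r}\le\Lambda/2+2N/r.
\]
In that event, $Y=56(\widehat\Lambda+2N/r)$ lies between $28\Lambda$ and $84\Lambda+224N/r$. By Lemma~\ref{lem:test} and Theorem~\ref{thm:main}, we have $\OPT\le7\tau\le28\Lambda$ and $\Lambda=O(\OPT)$. Since $N/r=O(n^3/Q)$, the theorem follows.
\end{proof}

\section{Lower bound}

For binary dissimilarities, the guarantee of~\cite{GKBT} applies to the clustering itself and not just to its cost. A simple observation shows that Theorem~\ref{thm:estimate} cannot be strengthened in this way.

\begin{theorem}\label{thm:lb}
For every randomized algorithm that makes at most $Q$ adaptive queries and outputs a metric, there is an input with $\OPT=0$ on which its expected cost is at least $\frac12\big(\binom n2-Q\big)$.
\end{theorem}
\begin{proof}
Choose the distance of each pair independently and uniformly from $\{1,2\}$. Every such table is a metric. Condition on the algorithm's coins and on the answers it receives. Its output is then fixed, while each entry it has not queried is still uniform in $\{1,2\}$. So each of these entries differs from the output with probability at least $1/2$. The bound holds on average over the inputs, and therefore for some input.
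\end{proof}

\section{An improved constant}\label{sec:improve}

For symmetric $D$, the analysis above is wasteful in two places. The two markets at a point sell the same items, but we counted their full items separately. Also, the greedy choice of $H$ loses a factor $3$ where $2$ is possible.

\begin{theorem}\label{thm:twelve}
From any set $H$ of pairs that meets every broken triangle, one can compute a metric of cost at most $6|H|$ in time $O(n^4)$. Metric repair and increase-only repair have deterministic polynomial-time $12$-approximations.
\end{theorem}
\begin{proof}
\emph{Sharing the markets.} Fix a point $u$ that lies in $h$ pairs of $H$. By symmetry, the two markets at $u$ have the same items and the same cost function. Run the forward market until its $h+1$ initial buyers are inserted, and make a copy of this state.

Complete the forward market as before, and call its set of full items $A$. In the copy, which also has capacity $2$, insert three more buyers for each $v$ with $\{u,v\}\in H$. Use the result as the backward market at $u$, and call its set of full items $B$. The proof of Lemma~\ref{lem:key} still applies: Lemma~\ref{lem:hall} now gives $2|L|>4|F|$, which is the same inequality as before.

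We claim that $|A\cup B|\le5h/2$. Suppose that at the time of copying, $s$ items have load $2$ and $t$ items have load $1$. Then $2s+t\le h+1$. If $s=0$, then $A=\emptyset$ and $|B|\le\lfloor(4h+1)/2\rfloor=2h$. So assume that $s\ge1$.

Let $A$ contain $k_1$ items that had load $1$, and $k_0$ items that had load $0$, at the time of copying. Filling them takes at least $k_1+2k_0$ further insertions. By the time the last of them fills, at most $s+k_1+k_0-1$ further buyers have been inserted. Hence $k_0\le s-1$, which also holds trivially if $k_0=k_1=0$.

Let $t'$ of the $t$ items of load $1$ lie outside $B$. By~\eqref{eq:load}, they still have load $1$ in the backward market, so $2|B|+t'\le4h+1$. The $s$ items of load $2$ all lie in $B$. Therefore
\[
|A\cup B|\le|B|+t'+k_0\le\frac{4h+1+t'}2+s-1\le\frac{4h-1+(t+2s)}2\le\frac{5h}2.
\]
Summing over $u$, at most $5|H|$ pairs are pruned, so $\cost(\rho)\le6|H|$. With the set $H$ from the proof of Theorem~\ref{thm:variants}, this gives the factor $12$ for increase-only repair.

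\emph{A smaller triangle cover.} We find $H$ with $|H|\le2\tau$ by the argument of Krivelevich~\cite{Kri}. Start with $H=\emptyset$, and solve the linear program
\[
\min\ \sum_ex_e\quad\text{subject to }x\ge0\text{ and }\sum_{e\in T}x_e\ge1\text{ for each broken triangle $T$ not met by }H.
\]
Its initial value is at most $\tau$. While the optimal solution found has a pair with $x_e\ge1/2$, add that pair to $H$ and solve again. Each such step lowers the value by at least $1/2$.

Let $\sigma$ be the final value, so that $|H|\le2(\tau-\sigma)$. Let $P$ be the support of the final solution. All its coordinates are below $1/2$, so every remaining broken triangle has all three sides in $P$. By complementary slackness, an optimal dual solution puts total weight $1$ on the triangles through each pair of $P$. Hence $|P|\le3\sigma$.

Greedily split $V$ into two parts so that at least half of the pairs in $P$ cross the split, and add the other pairs of $P$ to $H$. Every triangle has a side within one part, so $H$ now meets all broken triangles. Moreover,
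\[
|H|\le2(\tau-\sigma)+\tfrac32\sigma\le2\tau.
\]
The resulting metric has cost at most $12\tau\le12\cdot\OPT$.
\end{proof}

\section{Conclusions}

Broken triangles determine the cost of repairing a table of dissimilarities up to a constant factor, for real values just as for binary ones. This gives a constant-factor approximation for metric repair and allows its cost to be estimated from few queries.

The best possible factor remains open. It is at most $12$, and it is at least $2$ under the Unique Games Conjecture~\cite{FRV}. We also do not know whether the additive term $n^3/Q$ is optimal for estimation, or whether a constant factor can be attained in the $O(n^3)$ time that pivoting takes. We have not evaluated the algorithm experimentally.

\end{document}
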